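\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}

\title{On the Flexibility of Milnor Fibres and Contact Links\\ of Isolated Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

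\begin{document}
\maketitle

\begin{abstract}
Fr\"uhbis-Kr\"uger and Zach traced the unexpected vanishing $2$-cycle of certain determinantal threefold singularities to the exceptional $\PP^1$ of a Tjurina modification. We show that any connected projective variety can take the place of this $\PP^1$, and is then homotopy equivalent to the Milnor fibre of an isolated singularity. If the variety is simply connected, both the Stein structure of this Milnor fibre and the contact structure of the link are classified by the homotopy type and the stable tangent bundle. As a consequence, the contact link of a normal isolated singularity does not determine whether it is rational, Cohen-Macaulay or Du Bois, nor does it determine the multiplicity or the dual complex. In every dimension $n\geq 3$, a single contact manifold is the link of rational singularities of unbounded multiplicity and of infinitely many normal singularities which are not Cohen-Macaulay.
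\end{abstract}

\section{Introduction}

The link and the Milnor fibre are the two basic manifolds attached to an isolated singularity. One would like to know what they look like and how much they remember of the singularity. For complete intersections, the Milnor fibre is a bouquet of spheres of middle dimension (\cite{Mil}, \cite{Ham}). For normal surfaces, the oriented link determines the resolution graph \cite{Neu}. Hence it detects rationality, and it gives the multiplicity of a rational singularity \cite{Art}.

In higher dimension the link can be a standard sphere \cite{Bri}, and one turns to its contact structure (see \cite{Var} and the survey \cite{PP}). This is a much finer invariant (\cite{Ust}, \cite{EL}). McLean \cite{McL} proved that it detects smoothness of normal threefolds. He also proved that it detects canonical singularities and their minimal discrepancy, when the first Betti number of the link vanishes. As a Gorenstein singularity is canonical precisely when it is rational, it is natural to ask whether the contact link detects rationality in general. The same question arises for the other data which the link provides in dimension $2$: the multiplicity of a rational singularity and the dual complex of a resolution.

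Beyond complete intersections there are few general results on Milnor fibres. Their first Betti number vanishes if the singularity is normal \cite{GS}, whereas links can have arbitrary fundamental groups (\cite{KK}, \cite{Kol}). Fr\"uhbis-Kr\"uger and Zach \cite{FZ} studied Cohen-Macaulay threefold singularities in $\C^5$ by means of the Tjurina modification \cite{Tj}. They found that the exceptional $\PP^1$ survives in the Milnor fibre as a vanishing cycle below the middle dimension. For their series $\Pi_k$ it is the only vanishing cycle, although the Tjurina number $2k-1$ is unbounded.

In this article we show that the series $\Pi_k$ is the first case of a general phenomenon, and use this to answer the above questions. Every connected projective variety $Z$, however singular, is the exceptional set of a modification of the same kind and is homotopy equivalent to a Milnor fibre (Theorem~\ref{thm:realization}). For the singularities obtained in this way with $Z$ simply connected, three sets of data are equivalent: the contact link, the Milnor fibre as a Stein domain, and the homotopy type of $Z$ together with a stable vector bundle (Theorem~\ref{thm:classification}). On the other hand, the algebraic properties of the singularity depend on the scheme structure and the Hodge theory of $Z$. Playing these two facts against each other, we obtain:
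\begin{itemize}
\item for every $n\geq3$, one contact manifold which is the link of $n$-dimensional rational singularities of unbounded multiplicity, and also of infinitely many normal singularities which are neither Cohen-Macaulay nor Du Bois (Theorem~\ref{thm:curves});
\item for every $n\geq5$, normal singularities with contactomorphic links whose dual complexes have different Betti numbers (Theorem~\ref{thm:dual}).
\end{itemize}
In large dimension, even the Stein Milnor fibre of a normal singularity detects neither rationality nor the dual complex.

The symplectic input is the $h$-principle for subcritical Stein domains of Cieliebak and Eliashberg \cite{CE}. We reach it through a local version, without any homogeneity, of a theorem of Biran and Jerby \cite{BJ}: the affine part of a projective manifold with small dual is subcritical. Prescribing the exceptional set in order to control a link is the strategy of Kapovich and Koll\'ar \cite{KK}, who work with divisors. Here the exceptional sets have high codimension.

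Section~2 collects the known facts which we need. In Section~3 we construct modifications with prescribed exceptional scheme. The Milnor fibres and links are classified in Section~4, and Section~5 applies the classification to explicit curves and surfaces.

\section{Basic facts on links and Stein domains}

Let $(X,0)\subset(\C^e,0)$ be a reduced isolated singularity of pure dimension $n$ and let $\rho=\sum|x_i|^2$. For small $\varepsilon>0$ the complex tangencies form a cooriented contact structure $\xi$ on the link $L=X\cap\{\rho=\varepsilon\}$. Up to contactomorphism, one may replace the coordinates $x_i$ by any holomorphic functions which have $0$ as their only common zero and immerse $X\setminus\{0\}$ (\cite{Var}, \cite{CNP}). In particular, an irreducible $X$ and its normalization $X^\nu$ have the same contact link. All contactomorphisms below preserve coorientations.

A \emph{Stein domain} is a compact complex manifold $W$ with boundary, together with a strictly plurisubharmonic function which has $\partial W$ as its regular maximal level set. Two Stein domains are \emph{deformation equivalent} if, after a diffeomorphism, they are joined by a smooth path of such structures. Their boundaries are then contactomorphic by Gray's theorem. If $f:\cX\to\C$ is a smoothing of $X$, the Milnor fibre
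\[
M=\{f=t\}\cap\{\rho\leq\varepsilon\},\qquad 0<|t|\ll\varepsilon,
\]
is a Stein domain whose boundary is contactomorphic to $L$.

A Stein domain $W$ of complex dimension $n$ is \emph{subcritical} if its function is Morse and all indices are at most $n-1$. Then $W$ has the homotopy type of a complex of dimension at most $n-1$, and the inclusion $\partial W\to W$ is $n$-connected.

\begin{theorem}[{\cite[Chapters 14 and 15]{CE}, see also \cite{CE2}}]\label{thm:CE}
On a compact manifold of real dimension $2n\geq6$, two subcritical Stein structures which are homotopic as almost complex structures are joined by a path of Stein structures.
\end{theorem}

The diffeomorphism needed to apply this theorem is supplied by the theory of thickenings (\cite{Maz}, \cite{Wal}). We include the standard argument.

\begin{corollary}\label{cor:thick}
Let $W,W'$ be connected subcritical Stein domains of complex dimension $n\geq3$, and suppose that $\pi_1(W)$ has trivial Whitehead group. If there is a homotopy equivalence $h:W\to W'$ such that $h^*TW'$ and $TW$ are stably isomorphic complex vector bundles, then $W$ and $W'$ are deformation equivalent.
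\end{corollary}

\begin{proof}
Bundles of complex rank $n$ on a complex of dimension at most $n-1$ are in the stable range. So $h$ is covered by a fibrewise complex linear isomorphism $TW\to TW'$. By the Smale--Hirsch theorem for manifolds with nonempty boundary, this bundle map is homotopic to the differential of an immersion $j:W\to\operatorname{int}W'$.

The union $A\subset W$ of the stable manifolds of the critical points is compact and has dimension at most $n-1$. As $2(n-1)<2n$, a small perturbation makes $j$ injective on $A$, hence near $A$. The downward gradient flow compresses $W$ into any neighbourhood of $A$. We may therefore assume that $j$ is an embedding.

Let $B=W'\setminus\operatorname{int}j(W)$. This is a deformation retract of $W'\setminus j(A)$, and $j(A)$ has codimension at least $4$. Hence the inclusions identify the fundamental groups of $j(\partial W)$, $\partial W'$, $B$ and $W'$. Excision in the universal cover shows that $j(\partial W)\to B$ is a homotopy equivalence, and by duality $B$ is an $h$-cobordism. By the $s$-cobordism theorem it is a product. Thus $j$ is isotopic through embeddings to a diffeomorphism. Under this diffeomorphism the two almost complex structures are homotopic, and Theorem~\ref{thm:CE} applies.
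\end{proof}

\begin{remark}\label{rem:hodge}
We also recall two facts from Hodge theory. Let $X$ be a normal isolated singularity and $\pi:\tilde Y\to X$ a resolution for which $E=\pi^{-1}(0)$ is the exceptional set and is a simple normal crossing divisor.
\begin{enumerate}[(1)]
\item $X$ is Du Bois if and only if $R^i\pi_*\cO_{\tilde Y}\to H^i(E,\cO_E)$ is bijective for all $i>0$. Moreover $H^i(E,\C)\to H^i(E,\cO_E)$ is surjective \cite{Ste}.
\item The dual complex $\Delta(X)$ of $E$ satisfies $H^i(\Delta(X),\Q)=W_0H^i(E,\Q)$ (see \cite{Pay}). For any resolution $Y\to X$ with exceptional set $Z$ over $0$, there is an exact sequence of mixed Hodge structures
\[
H^i_Z(Y)\to H^i(Z)\to H^i(L)\to H^{i+1}_Z(Y),
\]
and $H^i_Z(Y)$ has weights at least $i$ \cite{Dur}. Applying this to both $Y$ and $\tilde Y$ gives
\[
H^i(\Delta(X),\Q)\cong W_0H^i(L,\Q)\cong W_0H^i(Z,\Q)\qquad(i>0).
\]
\end{enumerate}
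\end{remark}

\section{Tjurina modifications with prescribed exceptional set}

We start with the example which motivates everything else.

\begin{example}\label{ex:Pi}
Let $\cX\subset\C^6$ be defined by the $2$-minors of
\[
\begin{pmatrix} w&y&x\\ z&w+s&y+v^k\end{pmatrix},\qquad k\geq1.
\]
The function $s$ is a smoothing of the singularity $\Pi_k$ of \cite{FZ}. The Tjurina transform $\cY\subset\C^6\times\PP^1$ is given by the condition that $\sigma$ times the first row plus $\tau$ times the second row is zero. The chart $\sigma=1$ is an affine space with coordinates $(\tau,z,s,v)$, and the chart $\tau=1$ is one with coordinates $(\sigma,x,s,v)$. They are glued by
\begin{equation}\label{eq:glue}
\sigma=\tau^{-1},\qquad x=-\tau^3z+\tau^2s-\tau v^k .
\end{equation}
So $\cY$ is smooth, and $(s,v):\cY\to\C^2$ is a submersion.
\end{example}

The function $s$ alone accounts for the Betti numbers of the Milnor fibre. It is the second function $v$ which will control its Stein structure.

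\begin{definition}
A \emph{resolved pencil} of dimension $n$ consists of
\begin{itemize}
\item a normal isolated singularity $(\cX,0)$ of dimension $n+1$;
\item a resolution $\pi:\cY\to\cX$ which is an isomorphism over $\cX\setminus\{0\}$, with projective exceptional set $Z=\pi^{-1}(0)$;
\item functions $f,g\in\fm_{\cX,0}$ such that $(f,g):\cY\to\C^2$ is a submersion.
\end{itemize}
Its \emph{singularity} is $X=\{f=0\}\subset\cX$. We put $Y_t=\{f=t\}\subset\cY$ and $Y=Y_0$, and write $\theta\in\tilde K(Z)$ for the class of $T\cY|_Z$ in reduced topological complex $K$-theory.
\end{definition}

Since $\cX$ is normal, $X$ is a reduced isolated singularity, and $f$ is a smoothing of it. Since $Z$ is connected, $X$ is irreducible, and $Y$ is a resolution of $X^\nu$. The class $\theta$ is also that of $TY|_Z$.

\begin{construction}\label{cst}
Let $P$ be a connected projective manifold, $\cF$ a vector bundle on $P$, and $F$ a section of $\cF$ whose zero scheme $Z$ is nonempty and connected. Every connected projective scheme arises in this way, with $P=\PP^m$ and $\cF$ a sum of line bundles. Choose very ample line bundles $L_i$ and a surjection
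\[
a:V=L_1^{-1}\oplus\dots\oplus L_S^{-1}\longrightarrow\cF .
\]
We are free to \emph{enlarge} $V$ by the inverses of further very ample line bundles, extending $a$ by zero. Inside the total space of $V$ we define
\[
\cW=\{(p,u): u\in V_p,\ a(u)=F(p)\}.
\]
This is an affine bundle over $P$. Hence it is smooth, whatever the singularities of $Z$ may be. Omitting pull-backs from the notation, we have
\begin{equation}\label{eq:tangent}
[T\cW]=[TP]+[V]-[\cF],\qquad K_\cW=K_P\otimes\det\cF\otimes L_1\otimes\dots\otimes L_S .
\end{equation}

We regard $\Lambda=H^0(P,V^*)$ as a space of fibrewise linear functions on $V$. They generate the ideal of the zero section, which meets $\cW$ in the scheme $Z$. So $\Lambda$ generates the ideal of $Z$ in $\cW$. As $V^*$ is very ample, the evaluation map $\Phi:V\to\Lambda^*$ is proper, contracts the zero section to $0$, and embeds its complement. For $P=\PP^m$ and $L_i=\cO(1)$, the map $\Phi$ is the Tjurina modification of the variety of $(m+1)\times S$ matrices of rank at most $1$.
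\end{construction}

To obtain examples of small dimension, we cut $\cW$ down. Let $Z_e$ be the set of points at which the Zariski tangent space of the scheme $Z$ has dimension $e$, and put
\[
d(Z)=\max\{e+\dim Z_e : Z_e\neq\emptyset\}.
\]
Thus $d(Z)=2\dim Z$ if $Z$ is smooth, and $d(Z)=2$ if $Z$ is a reduced curve on a smooth surface.

\begin{proposition}\label{prp:cut}
Let $N=\dim\cW$ and $d(Z)<n<N$. Put $k=N-n+1$ and let $\lambda_1,\dots,\lambda_k\in\Lambda$ be general. Then a neighbourhood $\cY$ of $Z$ in $\cW\cap\{\lambda_3=\dots=\lambda_k=0\}$, with $f=\lambda_1$ and $g=\lambda_2$, defines a resolved pencil of dimension $n$ with exceptional set $Z$. The class $\theta$ is that of $T\cW|_Z$.
\end{proposition}

\begin{proof}
At a point $p\in Z_e$, the differentials of the elements of $\Lambda$ span the annihilator of $T_pZ$ in $T_p^*\cW$, which has dimension $N-e\geq k$. The $k$-tuples with linearly dependent differentials at $p$ therefore have codimension
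\[
N-e-k+1=n-e>\dim Z_e
\]
in $\Lambda^k$. Hence a general tuple has independent differentials along all of $Z$, and so on the preimage in $\cW$ of a small ball in $\Lambda^*$. There $\cY$ is smooth of dimension $n+1$, its normal bundle in $\cW$ is trivial, and $(f,g)$ is a submersion on it. Let $\cX$ be the normalization of $\Phi(\cY)$. As $Z$ is connected, $\cX$ has a single point over the origin, and $\cY\to\cX$ is an isomorphism away from that point.
\end{proof}

Since $V$ can be enlarged, the only restriction on the dimension is $n>d(Z)$. We next read off properties of the singularity from the scheme $Z$.

\begin{proposition}\label{prp:algebra}
Let $X$ be the singularity of the pencil in Proposition~\ref{prp:cut}.
\begin{enumerate}[(1)]
\item If $Z$ is a curve with $H^1(\cO_Z)=0$, then $X$ is normal and rational.
\item Suppose that $F$ is a regular section and $n=N-1$. If $H^1(Z,\operatorname{Sym}^jV^*)=0$ for all $j\geq0$, then $X$ is normal. If all higher cohomology of these bundles vanishes, then $X$ is rational.
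\item Let $c=\dim Z\geq1$. Then $R^c\pi_*\cO_Y$ surjects onto $H^c(\cO_Z)$. If the latter is nonzero, $X^\nu$ is neither rational nor Cohen-Macaulay.
\item If $Z$ is a reduced curve on a smooth surface, the multiplicity of $X^\nu$ is $K_Y\cdot Z+2-2p_a(Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We push forward the sequence $0\to\cO_\cY\xrightarrow{f}\cO_\cY\to\cO_Y\to0$. If $R^1\pi_*\cO_\cY=0$, we get $\cO_X=\pi_*\cO_Y$, so $X$ is normal. If all higher direct images of $\cO_\cY$ vanish, so do those of $\cO_Y$, and $X$ is rational. Let $I$ be the ideal of $Z$ in $\cY$. By the theorem on formal functions, $R^i\pi_*\cO_\cY$ vanishes for a given $i>0$ as soon as $H^i(I^j/I^{j+1})=0$ for all $j\geq0$.

In (1), each $I^j/I^{j+1}$ is a quotient of a sum of copies of $\cO_Z$, because $\Lambda$ generates $I$. On a curve its $H^1$ therefore vanishes. In (2), $Z$ has codimension $S$ in $\cY=\cW$ and is cut out by the tautological section of $V$. Hence $I^j/I^{j+1}=\operatorname{Sym}^jV^*|_Z$.

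The surjectivity in (3) holds because $R^{c+1}\pi_*$ vanishes on coherent sheaves. Since $n>d(Z)\geq2c$, the codimension of $Z$ in $Y$ exceeds $c$. So $H^c(Y,\cO)$ injects into $H^c(Y\setminus Z,\cO)=H^{c+1}_\fm(\cO_{X^\nu})$, and $c+1<n$.

In (4), the maximal ideal of $X^\nu$ generates the ideal of $Z$ in $Y$, since it contains $\Lambda$ and $Z$ is reduced. By birational invariance of Segre classes \cite[\S\S4.2, 4.3]{Ful}, the multiplicity is the degree of $s(Z,Y)$. As $Z$ is a local complete intersection curve, this is the degree of its conormal bundle. By adjunction it equals $K_Y\cdot Z-\deg\omega_Z$.
\end{proof}

\section{Vanishing cycles and Stein structures}

Throughout this section we consider a resolved pencil of dimension $n$. We embed $\cX$ in some $\C^e$ and regard $\rho=\sum|x_i|^2$ as a function on $\cY$ with zero set $Z$. The idea is to deform $\rho$ through the functions
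\[
\varphi_\kappa=\rho+\kappa|g|^2,\qquad\kappa\geq0 .
\]
The value of $\kappa$ which we shall need depends on the fibre $Y_t$. We therefore first need a Milnor radius which works for all $\kappa$ at once.

\begin{lemma}\label{lem:radius}
For every sufficiently small $\varepsilon>0$ there is $\delta>0$ such that $\varepsilon$ is a regular value of $\varphi_\kappa|_{Y_t}$ for all $\kappa\geq0$ and all $|t|\leq\delta$.
\end{lemma}

\begin{proof}
Let $C\subset\cY$ be the real analytic set where $\partial\rho\wedge df\wedge dg=0$. On $C$ we can write
\[
\partial\rho=-\lambda\,dg+\mu\,df
\]
with uniquely determined real analytic functions $\lambda,\mu:C\to\C$. Consider the closed semianalytic set
\[
C^+=\{y\in C:\lambda(y)g(y)\in\R_{\geq0}\}.
\]
A critical point $y$ of $\varphi_\kappa|_{Y_t}$ lies in $C$ and satisfies $\lambda=\kappa\bar g$. Hence it lies in $C^+$, and its critical value is $(\rho+\lambda g)(y)$.

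We claim that $C^+\cap Y$ is contained in $Z$ near $Z$. Otherwise the curve selection lemma gives a real analytic arc $\gamma$ in $C^+\cap Y$ with $\gamma(0)\in Z$ and $\gamma(s)\notin Z$ for $s>0$. Write $\pi(\gamma(s))=bs^k+\dots$ with $b\neq0$ and $k\geq1$. Then
\[
\partial\rho(\gamma')=k|b|^2s^{2k-1}(1+O(s))
\]
has positive real part for small $s>0$. As $f$ vanishes on the arc, this number equals $-\lambda\cdot(g\circ\gamma)'$. So $g\circ\gamma$ is not identically zero, and it has some order $l\geq1$ at $s=0$. We obtain
\[
\partial\rho(\gamma')=-\lambda g\cdot\frac{l}{s}\,(1+O(s)).
\]
The real part of the right hand side is at most $0$, a contradiction.

Now choose $\varepsilon$ so small that $\{\rho\leq\varepsilon\}$ is compact and $C^+\cap Y\cap\{\rho\leq\varepsilon\}\subset Z$. The set $\{y\in C^+:\rho+\lambda g=\varepsilon\}$ is closed and contained in $\{\rho\leq\varepsilon\}$, hence compact. It is disjoint from $Y$, because $\rho$ and $g$ vanish on $Z$. So $|f|$ is bounded away from zero on it.
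\end{proof}

We fix such $\varepsilon$ and $\delta$, and some $t$ with $0<|t|\leq\delta$. As $\pi$ is an isomorphism outside $Z$, the Milnor fibre of $X$ is $M=Y_t\cap\{\rho\leq\varepsilon\}$.

\begin{proposition}\label{prp:sub}
\begin{enumerate}[(1)]
\item There is a homotopy equivalence $M\simeq Z$ under which the stable class of $TM$ corresponds to $\theta$.
\item $M$ is deformation equivalent to a subcritical Stein domain.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma~\ref{lem:radius} for $\kappa=0$ and Ehresmann's theorem, $f$ makes $\{\rho\leq\varepsilon,\ |f|\leq\delta\}$ into a smooth fibre bundle over a disc. So $M$ and $Y\cap\{\rho\leq\varepsilon\}$ are deformation retracts of its total space. The inclusion of $Z$ into $Y\cap\{\rho\leq\varepsilon\}$ is a homotopy equivalence by the conical structure of $X$, see \cite[Proposition~4.3]{FZ}. Finally, $T\cY|_M\cong TM\oplus\C$.

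(2) All $\varphi_\kappa$ are strictly plurisubharmonic on $Y_t$. By Lemma~\ref{lem:radius}, the compact sets
\[
M_\kappa=Y_t\cap\{\varphi_\kappa\leq\varepsilon\}\subset M
\]
form a smooth family of Stein domains with $M_0=M$.

Let $y\in M$. Since $g|_{Y_t}$ is a submersion, there are holomorphic coordinates $(z_1,\dots,z_{n-1},g)$ on $Y_t$ near $y$. In these coordinates the real Hessians satisfy
\[
\operatorname{Hess}\varphi_\kappa=\operatorname{Hess}\rho+2\kappa\,|dg|^2 .
\]
The quadratic form $Q=\operatorname{Hess}_y\rho$ satisfies $Q(u)+Q(iu)>0$ for $u\neq0$. So a real subspace $R\subset\ker dg$ on which $Q\leq0$ has $R\cap iR=0$, and hence $\dim R\leq n-1$. It follows that $Q$ is positive definite on a real subspace $R'\subset\ker dg$ of dimension $n-1$. For all large $\kappa$, the form $\operatorname{Hess}\varphi_\kappa$ is then positive definite on the $(n+1)$-dimensional space $R'\oplus\C\,\partial/\partial g$, on a neighbourhood of $y$ which does not depend on $\kappa$.

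Finitely many such neighbourhoods cover $M$. For large $\kappa$ the coordinate Hessian of $\varphi_\kappa$ thus has at least $n+1$ positive eigenvalues at every point of $M_\kappa$. This property survives a $C^2$-small perturbation, supported in the interior, which makes $\varphi_\kappa$ a Morse function. All its critical points then have index at most $n-1$.
\end{proof}

We can now prove the two general results.

\begin{theorem}\label{thm:realization}
Let $Z$ be a connected projective scheme and $n>d(Z)$. Then there is a reduced irreducible isolated singularity $X$ of dimension $n$ with a smoothing whose Milnor fibre is homotopy equivalent to $Z$ and deformation equivalent to a subcritical Stein domain.
\end{theorem}

\begin{proof}
Apply Construction~\ref{cst} with $V$ so large that $N>n$, and then Propositions~\ref{prp:cut} and~\ref{prp:sub}.
\end{proof}

The total space of this smoothing is normal, but $X$ need not be. By \cite{GS} it cannot be normal if $b_1(Z)>0$. Sufficient conditions for normality are given in Proposition~\ref{prp:algebra}.

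\begin{theorem}\label{thm:classification}
Let $X,X'$ be the singularities of two resolved pencils of the same dimension $n\geq3$, with exceptional sets $Z,Z'$ and tangent classes $\theta,\theta'$. Suppose that $\pi_1(Z)$ has trivial Whitehead group, for instance that $Z$ is simply connected. Then the following are equivalent.
\begin{enumerate}[(a)]
\item The Milnor fibres $M$ and $M'$ are deformation equivalent Stein domains.
\item The links $L$ and $L'$ are contactomorphic.
\item There is a homotopy equivalence $h:Z\to Z'$ with $h^*\theta'=\theta$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{prp:sub} we may take $M$ and $M'$ to be subcritical, and replace $(Z,\theta)$ and $(Z',\theta')$ by $(M,TM)$ and $(M',TM')$. Then (c) implies (a) by Corollary~\ref{cor:thick}, and (a) implies (b) by Gray's theorem.

Let $\psi:L\to L'$ be a contactomorphism. The inclusions $\iota:L\to M$ and $\iota':L'\to M'$ are $n$-connected, and $M$ and $M'$ are homotopy equivalent to complexes of dimension at most $n-1$. So there is a map $\sigma:M\to L$ with $\iota\sigma\simeq\operatorname{id}$, and $h=\iota'\psi\sigma$ induces isomorphisms on $\pi_j$ for $j\leq n-1$. Because of the bound on the dimensions, $h$ is a homotopy equivalence \cite[Theorem~1]{Whi}. Finally $\iota^*TM\cong\xi\oplus\C$, and likewise for $M'$. As $\psi^*\xi'\cong\xi$ as complex vector bundles, we get $h^*TM'\cong\sigma^*(\xi\oplus\C)\cong TM$.
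\end{proof}

The condition on the tangent classes can be met by enlarging $V$.

\begin{lemma}\label{lem:match}
Let $Z\subset\PP^m$ and $Z'\subset\PP^{m'}$ be as in Construction~\ref{cst}, with $\cF$ and $\cF'$ sums of line bundles. Let $h:Z\to Z'$ be a homotopy equivalence which preserves the hyperplane class. Then, for every sufficiently large $N$, we can enlarge $V$ and $V'$ such that $\dim\cW=\dim\cW'=N$ and $h^*[T\cW'|_{Z'}]=[T\cW|_Z]$.
\end{lemma}

\begin{proof}
Let $\ell\in K(Z)$ be the class of $\cO(1)$. By \eqref{eq:tangent}, the difference of the two tangent classes lies in the subring $\Z[\ell,\ell^{-1}]$. As $\ell^{-1}-1$ is nilpotent, this subring equals $\Z[\ell^{-1}]=\ell^{-1}\Z[\ell^{-1}]$. So the difference is an integral combination of $\ell^{-1},\ell^{-2},\dots$. We cancel it by adding summands $\cO(-j)$ to $V$ or to $V'$, according to the signs of the coefficients. Afterwards we may add the same number of copies of $\cO(-1)$ to both.
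\end{proof}

\begin{corollary}
Let $Z,Z'$ be simply connected projective schemes, and suppose that some homotopy equivalence $Z\to Z'$ pulls an ample class back to an ample class. Then, in every sufficiently large dimension, $Z$ and $Z'$ are the exceptional sets of resolutions of two normal isolated singularities with contactomorphic links.
\end{corollary}

\begin{proof}
Embed both schemes by the same multiple of the given classes. Apply Lemma~\ref{lem:match}, Proposition~\ref{prp:cut} and Theorem~\ref{thm:classification}, and normalize.
\end{proof}

\section{Singularities with the same contact link}

We begin with the case where $Z$ is homotopy equivalent to a bouquet of $r$ spheres $S^2$. A stable complex vector bundle on $Z$ is then determined by $c_1\in\Z^r$, and every automorphism of $\Z^r$ comes from a self-equivalence of $Z$. So by Theorem~\ref{thm:classification} the Milnor fibre depends only on $n$, on $r$, and on the greatest common divisor $k$ of the entries of $c_1$. We denote this Stein domain by $W(n,r,k)$.

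\begin{example}
In Example~\ref{ex:Pi}, formula \eqref{eq:glue} shows that $Z=\PP^1$ has self-intersection $-3$ in the surface $s=v=0$. Hence $K_Y\cdot Z=1$. All singularities of the series $\Pi_k$ therefore have the same Stein Milnor fibre $W(3,1,1)$, and their links are contactomorphic.
\end{example}

\begin{theorem}\label{thm:curves}
Let $n\geq3$.
\begin{enumerate}[(1)]
\item For all $r\geq2$ and $k\geq1$, there are rational isolated singularities of dimension $n$ and arbitrarily large multiplicity with Milnor fibre $W(n,r,k)$.
\item For every $q\geq2$, there is a normal isolated singularity of dimension $n$ with contact link $\partial W(n,2,1)$ and $\dim_\C R^1\pi_*\cO_Y\geq q-1$. It is not rational, not Cohen-Macaulay and not Du Bois.
\end{enumerate}
\end{theorem}

\begin{proof}
In both parts, $Z$ will be a reduced divisor on $P=\PP^1\times\PP^1$ and $\cF=\cO(Z)$. Then $d(Z)=2<n$. Start with any $V$ for which $N>n$, and enlarge it by one suitable summand. By \eqref{eq:tangent} we can in this way achieve
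\[
K_Y|_Z=\cO(\alpha,\beta)|_Z
\]
for any prescribed sufficiently large integers $\alpha$ and $\beta$.

(1) Let $Z$ be the union of $\PP^1\times\{0\}$ and $r-1$ distinct lines $\{x_i\}\times\PP^1$. This is a tree of $r$ rational curves with $H^1(\cO_Z)=0$. The degrees of $K_Y$ on its components are $\alpha,\beta,\dots,\beta$. We take $(\alpha,\beta)=(kj,k(j+1))$ with $j$ large. Then the Milnor fibre is $W(n,r,k)$. By Proposition~\ref{prp:algebra}, $X$ is rational of multiplicity $\alpha+(r-1)\beta+2$, which tends to infinity with $j$.

(2) Let $Z$ be the closure of the curve
\[
x\,(x-y^q)=0 .
\]
It consists of two smooth rational curves which meet only at the origin, with intersection multiplicity $q$. So $Z$ is homeomorphic to $S^2\vee S^2$ and $h^1(\cO_Z)=q-1$. The degrees of $K_Y$ on the components are $\beta$ and $q\alpha+\beta$. They are coprime if $\beta$ is a prime larger than $q\alpha$. The link of $X^\nu$ is then $\partial W(n,2,1)$.

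Proposition~\ref{prp:algebra}(3) gives all remaining claims except the last. For that, take a log resolution $\tilde Y\to Y$ of $Z$, and let $E$ be the preimage of $Z$. We have $H^1(E,\C)=H^1(\tilde Y,\C)=H^1(Y,\C)=0$. By Remark~\ref{rem:hodge}(1) it follows that $H^1(\cO_E)=0$. Since $R^1\pi_*\cO_{\tilde Y}=R^1\pi_*\cO_Y\neq0$, the singularity is not Du Bois.
\end{proof}

In part (2) it is $X$, and not its normalization, which comes with a smoothing. Using surfaces as exceptional sets, we obtain examples which are normal and smoothable at the same time.

\begin{theorem}\label{thm:plane}
For all sufficiently large $n$ there are two normal isolated singularities of dimension $n$ with deformation equivalent Milnor fibres, one of which is rational while the other is not Cohen-Macaulay.
\end{theorem}

\begin{proof}
Let $P=\PP^3$, and let $Z$ and $Z'$ be defined by $F=x_0$ and $F'=x_0^4$. Apply Lemma~\ref{lem:match} to the identity map of the underlying plane, and take $n=N-1$. The Milnor fibres are deformation equivalent by Theorem~\ref{thm:classification}. On any surface in $\PP^3$ the groups $H^1(\cO(j))$ vanish, and on a plane so do the groups $H^2(\cO(j))$ for $j\geq0$. By Proposition~\ref{prp:algebra}(2), both singularities are normal and $X$ is rational. As $H^2(\cO_{Z'})=\C$, part (3) of that proposition shows that $X'$ is not Cohen-Macaulay.
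\end{proof}

Steenbrink and Stevens \cite{SS} showed that the weight filtration is not a topological invariant. Our last example shows that, for links, the contact structure does not determine even its lowest step.

\begin{theorem}\label{thm:dual}
For every $n\geq5$ there are two normal isolated singularities of dimension $n$ with contactomorphic links whose dual complexes have second Betti numbers $0$ and $2$. For all sufficiently large $n$ they can be chosen smoothable, with deformation equivalent Milnor fibres.
\end{theorem}

\begin{proof}
Consider the irreducible plane quintics $C_i=\{G_i=0\}$ with
\[
G_1=y^2z^3-x^3(x^2-z^2),\qquad G_2=y^2z^3-x(x^2-z^2)^2 .
\]
Both have a unibranch singular point at $(0:1:0)$. Apart from it, $C_1$ has one ordinary cusp and its normalization is elliptic, while $C_2$ has two nodes and is rational. So $C_1$ is homeomorphic to a torus and $H^1(C_1)$ has weight $1$, whereas $C_2\simeq S^1\vee S^1\vee S^2$ and $H^1(C_2)$ has weight $0$.

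Let $p:T\to\PP^2$ be the total space of $\cO(5)$, with fibre coordinate $w$, and let $P\supset T$ be its completion to a $\PP^1$-bundle. The divisors
\[
Z_i=\{w(w-G_i)=0\}\subset T
\]
are linearly equivalent on $P$. We can therefore use the same $\cF$ and the same $V$ for both. Each $Z_i$ consists of two copies of $\PP^2$ glued along $C_i$, and $d(Z_i)=4$.

Up to homotopy, $C_i$ has one $0$-cell, two $1$-cells and one $2$-cell with zero cellular boundary. We replace $Z_i$ by the double mapping cylinder of $\PP^2\leftarrow C_i\to\PP^2$. As $\PP^2$ is simply connected, the $0$-cell and the $1$-cells of $C_i$ give rise to $\PP^2\vee\PP^2\vee S^2\vee S^2$. The $2$-cell gives rise to a $3$-cell. By the Hurewicz theorem, its attaching map is determined by its cellular boundary $(5,-5,0,0)$. For both values of $i$ we thus have
\[
Z_i\simeq A\vee S^2\vee S^2,\qquad A=(\PP^2\vee\PP^2)\cup_{(5,-5)}e^3 .
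\]
The class $c_1(p^*\cO(1))$ has degree $1$ on the lines of both planes. By a self-equivalence which fixes $A$ and adds multiples of a line to the two spheres, we can make it vanish on the spheres. Hence there is a homotopy equivalence $h:Z_1\to Z_2$ which preserves this class.

Maps from a complex of dimension $4$ to $\PP^2$ are classified by $H^2$, so $p\circ h\simeq p$. By \eqref{eq:tangent}, the classes $\theta_1$ and $\theta_2$ are restrictions of one class on $T\simeq\PP^2$. Therefore $h^*\theta_2=\theta_1$, and Theorem~\ref{thm:classification} applies in every dimension $n\geq5$.

On the other hand, the Mayer--Vietoris sequence
\[
0\to H^1(C_i)\to H^2(Z_i)\to H^2(\PP^2)\oplus H^2(\PP^2)
\]
gives $W_0H^2(Z_1,\Q)=0$ and $W_0H^2(Z_2,\Q)=\Q^2$. By Remark~\ref{rem:hodge}(2), these are the second cohomology groups of the dual complexes of $X_1^\nu$ and $X_2^\nu$.

For the last statement we take $n=N-1$. Every line bundle on $P$ restricts to some $p^*\cO(j)$ on $T$, and $p_*\cO_{Z_i}=\cO\oplus\cO(-5)$. So $H^1(Z_i,\operatorname{Sym}^jV^*)=0$ for all $j$, and $X_i$ is normal by Proposition~\ref{prp:algebra}(2).
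\end{proof}

The examples are summarized in Table~\ref{tab}. Within each block the contact link is the same.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|l|}
\hline
scheme $Z$ & $n$ & homotopy type of $M$ & singularity $X^\nu$\\
\hline
$\PP^1$ & $3$ & $S^2$ & $\Pi_k$, Tjurina number $2k-1$\\
\hline
$xy=0$ & $\geq3$ & $S^2\vee S^2$ & rational, multiplicity $2j+3$\\
$x(x-y^q)=0$ & $\geq3$ & $S^2\vee S^2$ & not Cohen-Macaulay\\
\hline
plane & large & $\PP^2$ & rational\\
quadruple plane & large & $\PP^2$ & not Cohen-Macaulay\\
\hline
$w(w-G_1)=0$ & $\geq5$ & $A\vee S^2\vee S^2$ & $b_2(\Delta)=0$\\
$w(w-G_2)=0$ & $\geq5$ & $A\vee S^2\vee S^2$ & $b_2(\Delta)=2$\\
\hline
\end{tabular}
\caption{Normal isolated singularities with contactomorphic links}
\label{tab}
\end{table}

\begin{remark}
We close with the limits of these results.
\begin{enumerate}[(1)]
\item The bound $n\geq3$ in Theorem~\ref{thm:curves} is sharp, by the theorems of Neumann and Artin quoted in the introduction.
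\item A simply connected subcritical Stein threefold is homotopy equivalent to a bouquet of $2$-spheres. If $c_1\neq0$, it is therefore some $W(3,r,k)$ with $r,k\geq1$, and it is the Milnor fibre of a rational singularity. For $r\geq2$ this is Theorem~\ref{thm:curves}. For $r=1$ take $P=Z=\PP^1$, $\cF=0$ and $V=\cO(-1)^{k+2}$. We have not treated the case $c_1=0$.
\item The singularities of Theorem~\ref{thm:curves} are not $\Q$-Gorenstein, since $c_1$ of their links has infinite order. By \cite{McL}, the simply connected link of a canonical singularity is never contactomorphic to the link of a non-rational normal one. Our method does not decide whether the contact link determines the multiplicity or the dual complex of a Gorenstein singularity.
\item We do not know whether every connected projective variety with $b_1=0$ is homotopy equivalent to the Milnor fibre of a \emph{normal} isolated singularity.
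\end{enumerate}
\end{remark}

\end{document}
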